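\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\enc}{\mathsf{Enc}}
\newcommand{\dec}{\mathsf{Dec}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\addr}{addr}
\DeclareMathOperator{\tr}{tr}

\title{On Inapproximability Parameterized by Treewidth:\\ Exponential Lower Bounds from $\FPT\ne\W[2]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

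\begin{document}
\maketitle

\begin{abstract}
Dynamic programming solves Max-3SAT, Max-Cut and many other problems in time $2^{O(w)}\poly(N)$ on instances of size $N$ and treewidth $w$.

The usual reason to believe that approximation cannot avoid this exponential was Gap-ETH, which falls with the recently announced refutations of the Exponential Time Hypothesis. The lower bounds for exact algorithms have since been derived again from standard assumptions of parameterized complexity, by reductions that create no gap.

In this paper, we prove the treewidth form of Gap-ETH assuming only $\FPT\ne\W[2]$, which is implied by $\FPT\neq\W[1]$. There is a constant $\eps>0$ such that no $2^{o(w)}\poly(N)$-time algorithm distinguishes satisfiable 3CNF formulas from those in which every assignment violates more than an $\eps$ fraction of the clauses. The same bound holds for approximating Max-Cut, Weighted Vertex Cover and Weighted Independent Set within some constant factor. In particular, polynomial-time approximation schemes for these problems stop at treewidth $O(\log N)$, just as exact algorithms do.

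The proof rests on a new PCP theorem. It checks an arbitrary function of $s$ bits, given by its truth table, with a constant number of queries, size $2^{O(s)}$ and treewidth $O(s)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Treewidth} measures how well an instance can be taken apart along small separators. Given a tree decomposition of width $w$, dynamic programming solves Max-3SAT, Max-Cut and Weighted Vertex Cover in time $2^{O(w)}\poly(N)$, where $N$ is the input length. A long line of work has shown that such algorithms are optimal under the Exponential Time Hypothesis (ETH) \cite{IP01} or its strong version; see, for example, \cite{LMS18}.

For approximation algorithms, the matching lower bound came from a stronger assumption. \emph{Gap-ETH} \cite{Din16,MR17} asserts that it takes time $2^{\Omega(n)}$ to distinguish a satisfiable 3CNF formula on $n$ variables from one that is far from satisfiable. Since $w\le n$, it excludes approximation schemes that run in time $2^{o(w)}\poly(N)$. It was a well-known open problem to derive Gap-ETH from ETH. The obstacle was that the shortest known constant-query PCPs have superlinear length.

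In October 2026, two preprints \cite{OAI26,Ant26} announced $2^{o(n)}$-time algorithms for 3SAT, contradicting both hypotheses. The exact lower bounds for treewidth were quickly put on other foundations. Molter \cite{Mol26} derived them from $\FPT\ne\W[1]$, and Lampis and Vasilakis \cite{LV26} showed that their pathwidth versions are equivalent to $\mathsf{XNLP}\not\subseteq\FPT$. Behind such results is the hardness of problems parameterized by width divided by $\log N$ \cite{BGNS21}.

These reductions create no gap. For approximation, the best surviving bound that we know of assumes that 3SAT needs time $2^{n^{1-o(1)}}$ and applies Dinur's PCP \cite{Din07}. It excludes time $2^{w^{1-\gamma}}\poly(N)$ for each fixed $\gamma>0$; see \cite[Section 5]{MIT26}, where the underlying observation is credited to Manurangsi. A bound of the form $2^{\Omega(w)}$ cannot be reached through the number of variables any more. Under $\FPT\ne\W[1]$, it was to our knowledge open even whether Max-3SAT has a polynomial-time approximation scheme at polylogarithmic treewidth.

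Moreover, approximation now does help in some cases. Suppose that every variable occurs a bounded number of times. By removing bags of the decomposition, one can discard an $\eps$ fraction of the clauses so that every remaining component has $O(w/\eps)$ variables. The new algorithms then solve the gap problem in time $2^{o(w)}\poly(N)$. The exact problem, in contrast, stays hard with three occurrences per variable \cite[Theorem 5]{LV26}. This leaves the following question.

\begin{center}
\emph{Does approximating Max-3SAT require time exponential in the treewidth?}
\end{center}

\subsection{Our Contribution}

We answer this question affirmatively under $\FPT\ne\W[2]$ (Section~\ref{sec:res1}). The answer follows from a PCP theorem for circuits in which the treewidth is logarithmic in the number of gates of each layer (Section~\ref{sec:res2}). None of our proofs depends on \cite{OAI26,Ant26}.

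\subsubsection{Exponential Hardness of Approximation in Treewidth}\label{sec:res1}

In $(1,1-\eps)$-Gap-3SAT, the input is a 3CNF formula together with a tree decomposition of its primal graph. The task is to decide whether the formula is satisfiable or every assignment violates more than an $\eps$ fraction of its clauses. We write $N$ for the input length and $w$ for the width of the decomposition.

\begin{theorem}\label{thm:main}
There is a constant $\eps>0$ such that $(1,1-\eps)$-Gap-3SAT is $\W[2]$-hard parameterized by $\lceil w/\log N\rceil$. Consequently, if $\FPT\ne\W[2]$ and $g\ge1$ is any computable, nondecreasing and unbounded function, then the problem
\begin{itemize}
\item cannot be solved in time $2^{w/g(w)}\poly(N)$, and
\item cannot be solved in polynomial time on instances with $w\le g(N)\log N$.
\end{itemize}
\end{theorem}

Both bounds are matched by exact dynamic programming. The assumption follows from $\FPT\ne\W[1]$, and also from the exponential hardness of CNF-SAT with unbounded clause width \cite[Theorem 3]{LV26}. Local gadgets carry the result over to graphs.

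\begin{corollary}\label{cor:graphs}
There is a constant $\eps>0$ such that, unless $\FPT=\W[2]$, both lower bounds of Theorem~\ref{thm:main} hold for:
\begin{itemize}
\item $(1-\eps)$-approximation of Max-Cut on simple unweighted graphs,
\item $(1-\eps)$-approximation of Weighted Independent Set with unary weights,
\item $(1+\eps)$-approximation of Weighted Vertex Cover with unary weights.
\end{itemize}
\end{corollary}

\subsubsection{A PCP Theorem with Logarithmic Treewidth}\label{sec:res2}

We consider circuits over $\F_2$ in which additions are free and multiplications are arranged in layers.

\begin{theorem}[Special case of Theorem~\ref{thm:pcp}]
Consider a circuit with $n$ inputs, $H$ layers containing $R_1,\dots,R_H$ binary multiplications, and $R_{H+1}$ outputs. Let $L=H^2+\sum_h\log(2R_h)$. The question whether some input makes all outputs zero reduces, in time $2^{O(L+n^{2/3})}$, to $(1,1-\eps)$-Gap-3SAT with treewidth $O(n+L)$. Here $\eps>0$ is an absolute constant.
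\end{theorem}

Every function of $s$ bits has such a circuit with $L=O(s)$, and the full theorem also lets us decode a solution from any nearly satisfying assignment. Thus a lookup in a table of size $2^s$ can be verified with constant gap at the price of $O(s)$ in treewidth. It is essential that this bound is linear. An extra factor of even $\log\log s$ would not give Theorem~\ref{thm:main}.

\subsection{Proof Overview}

A public-coin interactive oracle proof \cite{BCS16,RRR16} can be unfolded into a constraint satisfaction problem (CSP), with one copy of each message for every history of coins. The tree of histories is a tree decomposition. Its bags hold the bits that have been sent and may still be queried. To check a table of size $2^s$, we therefore want a protocol with $O(s)$ coins, $O(s)$ live bits, and a constant number of queries in total.

Protocols in the style of sumcheck \cite{LFKN92,GKR15} need little memory, but they have many rounds, and the prover needs to cheat in only one of them. We deal with this in two steps.

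\subsubsection{Tolerating a Constant Fraction of Faulty Rounds}

Each claim about the input has a \emph{level}, roughly the logarithm of the number of products needed to express it. One round of interaction lowers the level by a constant, and claims of very low level can be checked directly. Following Condon, Feigenbaum, Lund and Shor \cite{CFLS97}, we work on all levels in every round. A false claim then keeps moving down as long as it is remembered. There are $T=O(s)$ levels and rounds, however, so the full history has size $T^2$.

We keep only a summary of the history. Every dyadic interval of $2^i$ rounds owns a \emph{register}, which holds random combinations of recent claims with levels rounded up to multiples of $2^i$. The registers in use at any time have total size $O(T)$. A false claim survives a burst of faulty rounds by moving into a register of somewhat larger scale and back. This costs a number of levels proportional to the length of the burst, which the other rounds make up for.

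\subsubsection{Enforcing Consistency While Forgetting}

It remains to force the prover to report the same content for a register in different rounds. We cannot keep old messages, and testing the $\log T$ scales separately would divide the gap by $\log T$.

Instead, each message is encoded as a table. Every entry stacks fingerprints for all scales, and only one entry is used in comparisons with other rounds. The address of this entry is drawn a few bits at a time, so that only about a $g^{-5/4}$ fraction of a table of age $g$ is still live. These fractions have a bounded sum. Nearby rounds share most of their address bits, and the shared bits are drawn after both messages have been sent. This makes their fingerprints comparable.

\begin{remark}
The closest earlier protocols are those of \cite{CFLS97} and their generalization by Arnon, Chiesa and Yogev \cite{ACY22}. They achieve a constant number of queries over many rounds, but allow polynomial memory. Interactive oracle proofs of linear length \cite{BCGRS17,RR20} have length proportional to the size of the computation, or require it to have polynomial size, whereas our tables are exponentially larger than the treewidth. Stacking encodings that are queried at the same location, so that the gap is not divided among them, is the parallelization technique used in \cite{GLRSW24,GKMRW}. The counting of calm rounds in Section~\ref{sec:protocol} is the usual maximal inequality, in the role that it plays for depth-robust graphs \cite{EGS75}. To our knowledge, the multiscale registers and the gradually drawn addresses are new.
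\end{remark}

\section{Preliminaries}

\paragraph{Notations.} Logarithms are to base $2$, $[n]=\{1,\dots,n\}$, and $\tO(S)$ stands for $O(S\log^{O(1)}(2S))$. All intervals are intervals of integers. The \emph{density} of a set $B$ in a nonempty set $J$ is $|B\cap J|/|J|$. Distances between strings are relative Hamming distances. The size of a Boolean circuit counts its inputs and its gates of fan-in at most two.

\subsection{Constraint Satisfaction Problems and Treewidth}

A \emph{CSP} is a finite probability distribution over constraints on Boolean variables. Throughout, the arity is bounded by an absolute constant. The \emph{error} of an assignment is the probability that it violates a random constraint. The \emph{primal graph} joins two variables if they occur in a common constraint.

A \emph{tree decomposition} of a graph assigns a set of vertices, called a bag, to each node of a tree. Every edge must lie in a bag, and the bags containing any given vertex must form a nonempty subtree. The \emph{width} is the largest size of a bag minus one. Every clique is contained in a bag.

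A \emph{test} is a CSP whose variables are divided into \emph{inputs} and \emph{auxiliary} variables. Different tests never share auxiliary variables. A test has \emph{inner width} $w$ if it comes with a tree decomposition of width at most $w$ for its primal graph with the inputs deleted.

\subsection{Layered Circuits}

A \emph{layered circuit} of fan-in $d\ge2$ has inputs $x\in\F_2^n$ and layers $1,\dots,H$, where layer $h$ contains $R_h\geq 1$ gates. A \emph{form of depth $h$} is an affine combination of the inputs and the gates in layers $1,\dots,h$. Each gate in layer $h$ is a product of $d$ forms of depth $h-1$, some of which may be the constant $1$. The circuit has $R_{H+1}\geq1$ outputs, which are forms of depth $H$. An input is a \emph{solution} if all outputs vanish on it. The \emph{cost} of the circuit is
\[
L=H^2\log(2d)+\sum_{h=1}^{H+1}\log(2R_h).
\]

\subsection{Error Correcting Codes}

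\begin{theorem}[\cite{Spi96}]
There are constants $c\in\mathbb N$ and $\mu>0$ such that, for every $k$, there is a linear code $\enc:\F_2^k\to\F_2^{ck}$ of distance at least $\mu$. It has an encoding circuit of size $O(k)$ that can be constructed in polynomial time.
\end{theorem}

By prepending the message, we assume that $\enc$ is systematic. We write $\dec(y)$ for the message of a codeword nearest to $y$, with ties broken in a fixed way. Thus $\dec(y)=x$ whenever $y$ has distance less than $\mu/2$ from $\enc(x)$. We also need codes with small agreement.

\begin{lemma}\label{lem:rs}
For all integers $k,N\ge1$ and all $\delta\in(0,1)$, there is an $\F_2$-linear encoding of $k$ bits into $N$ symbols of $O(k/(\delta N)+\log(2N))$ bits each, such that the encodings of distinct messages agree in at most $\delta N$ symbols.
\end{lemma}

\begin{proof}
Evaluate polynomials of degree at most $\lfloor\delta N\rfloor$ at $N$ points of the field of size $2^b$, where $b=\lceil\max\{k/(\delta N),\log(2N)\}\rceil$.
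\end{proof}

\subsection{Probabilistically Checkable Proofs of Proximity}

We use PCPs of proximity (PCPPs), also called assignment testers \cite{BGHSV06,DR06}, of quasilinear size.

\begin{theorem}[{\cite{BS08} and \cite[Section 9]{Din07}}]\label{thm:pcpp}
There are a constant $c_0$ and a polynomial-time algorithm with the following property. Given a Boolean circuit of size $S$ whose input is divided into at most three strings, the algorithm outputs a test on these inputs with $\tO(S)$ constraints and variables, such that:
\begin{itemize}
\item (Completeness) Every accepted input extends to an assignment of error $0$.
\item (Soundness) If an assignment has error $\eps<1/c_0$, then there is an accepted input each of whose strings is within distance $c_0\eps$ of the assigned string.
\end{itemize}
\end{theorem}

The cited result is stated for one string and a constant-size alphabet, which we write in binary. For several strings, repeat the shorter ones until all lengths are within a factor of two. Let the circuit check that the copies are equal, and identify the copies in the resulting test.

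\section{$\W[2]$-Hardness of Approximation at Logarithmic Treewidth}

In this section we derive Theorem~\ref{thm:main} and Corollary~\ref{cor:graphs} from the following theorem. Its proof occupies Sections~\ref{sec:pcp}--\ref{sec:compile}.

\begin{theorem}\label{thm:pcp}
There are a constant $\eps>0$ and a deterministic algorithm with the following property. Given a layered circuit with $n$ inputs, fan-in $d$ and cost $L$, the algorithm runs in time $2^{O(L+n^{2/3})+d^{O(1)}}$. It outputs a 3CNF formula with a distinguished string $X$ of $cn$ variables, and a tree decomposition of width $O(n)+d^{O(1)}L$, such that:
\begin{itemize}
\item (Completeness) If $x$ is a solution, then some satisfying assignment has $X=\enc(x)$.
\item (Soundness) If an assignment violates at most an $\eps$ fraction of the clauses, then $\dec(X)$ is a solution.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
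We reduce from Dominating Set, which is $\W[2]$-complete \cite{DF95}. Let $G=(V,E)$ and $k\ge2$ be given. Let $s\ge2$ be the least power of two with $2^s\ge|V|$, and fix a surjection $\pi:\{0,1\}^s\to V$. We build a circuit of fan-in $k$ with inputs $x_1,\dots,x_k\in\{0,1\}^s$.

\begin{description}
\item[Indicator Layers:] For $h=1,\dots,\log s$, cut every $x_i$ into blocks of $2^h$ bits. For each block and each of its possible values, layer $h$ has a gate that indicates whether the block takes this value. The gate is the product of indicators for the two halves of the block. Indicators of single bits are affine. We have $R_h\le ks\cdot2^{2^h}$.
\item[Last Layer and Outputs:] For each $v\in V$, there is a gate, which is also an output, computing
\[
\prod_{i=1}^k\ \sum_{a\,:\,\pi(a)\text{ does not dominate }v}\mathbf 1[x_i=a].
\]
\end{description}

An input is a solution exactly when $\pi(x_1),\dots,\pi(x_k)$ dominate $G$. We have $n=ks$, $H=\log s+1$ and
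\[
L=O\big(s+\log s\cdot\log(ks)+\log^2s\cdot\log k\big)=O(s+\log^2k).
\]
Also $(ks)^{2/3}\le s+k^2$. Hence Theorem~\ref{thm:pcp} produces, in time $2^{k^{O(1)}}|V|^{O(1)}$, an equivalent instance of $(1,1-\eps)$-Gap-3SAT with $w\le k^{O(1)}\log|V|$. Taking disjoint copies ensures $N\ge|V|$. This proves $\W[2]$-hardness.

Let $\kappa=\lceil w/\log N\rceil$. If $g(w)\ge\kappa$, then $2^{w/g(w)}\le N$, and otherwise $w$ is bounded by a computable function of $\kappa$. Similarly, if $g(N)\ge\kappa$, then $w\le g(N)\log N$, and otherwise $N$ is bounded by a computable function of $\kappa$. So either of the two excluded algorithms would make the problem fixed-parameter tractable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
Take a formula with $m$ clauses, and repeat literals so that every clause has exactly three. Both reductions have one vertex per variable, at most one further shared vertex, and $O(1)$ private vertices per clause. They therefore increase the width by $O(1)$.

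For Max-Cut, add a vertex $o$, whose side of the cut stands for false. For each clause, add vertices $p_1,p_2,p_3,a,\bar a$. Join $p_j$ to the variable of the $j$th literal by a path of length one if the literal is negative, and of length two if it is positive. Add the edge $a\bar a$ and the triangles $p_1p_2a$ and $p_3\bar ao$. At best, a cut contains all path edges, the edge $a\bar a$, and two edges of each triangle. This is at most $11$ edges. Given the sides of the variables and of $o$, it is achievable exactly when the clause is satisfied. Thus a gap of $\eps$ becomes a gap of at least $\eps/11$.

For Independent Set, let the weight of a variable $x$ be its number of occurrences. All other vertices have weight one. For each occurrence of $x$, add a private neighbor of $x$. For each clause, add a triangle with one vertex per literal. Join this vertex to $x$ if the literal is $\neg x$, and to the private neighbor for that occurrence if the literal is $x$. If an independent set omits $x$, we may add all private neighbors of $x$, removing at most one triangle vertex for each. So the optimum is $3m$ plus the largest number of simultaneously satisfiable clauses. The total weight is $9m$, and taking complements gives the result for Vertex Cover.
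\end{proof}

\section{A PCP Theorem with Logarithmic Treewidth}\label{sec:pcp}

In this section we split Theorem~\ref{thm:pcp} into the two steps of the overview.

Let $T=2^\tau\ge64$ be a power of $64$. The \emph{rounds} are $0,\dots,T-1$. A \emph{dyadic interval of scale $i$} is an interval $I=[u,u+2^i)\subseteq[0,T)$ such that $2^i$ divides $u$. Its \emph{lifetime} is $[u,u+3\cdot2^i)\cap[0,T)$. Each round lies in at most three lifetimes of each scale.

\begin{definition}[Register Protocol]
A \emph{register protocol} with parameters $(n,T,D,r)$ is as follows.
\begin{itemize}
\item Each dyadic interval of scale $i$ owns a \emph{register}, whose length is fixed and at most $D(i+1)T/2^i$ bits.
\item The prover first fixes $x\in\F_2^n$. Before each round, the verifier tosses public coins, that is, it picks a uniform element of a fixed finite set. There are at most $2^r$ outcomes in total.
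\item In round $t$, the prover sends a message $M_t$. It contains one value, called a \emph{view}, for every register whose lifetime contains $t$. Thus $|M_t|\le12DT$.
\item The coins tossed before round $t$ determine a system of affine equations over $\F_2$ in the bits of $M_t$, and a Boolean circuit of size at most $D\sqrt T$. The inputs of the circuit are bits of $M_t$ and values of linear functions of $x$. The message is \emph{valid} if the equations hold and the circuit accepts.
\end{itemize}
A \emph{strategy} specifies each $M_t$ as a function of the coins tossed before round $t$.
\end{definition}

Nothing so far forces views from different rounds to be equal. The next definition describes what the CSP will guarantee.

\begin{definition}\label{def:explain}
A set $B$ of rounds \emph{explains} an execution if
\begin{enumerate}
\item[(i)] $M_t$ is valid for every $t\notin B$, and
\item[(ii)] whenever $B$ has density at most $1/20$ in the lifetime of a register, all rounds of this lifetime outside $B$ have the same view of the register.
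\end{enumerate}
The \emph{defect} of the execution is the least value of $|B|/T$ over all sets $B$ that explain it.
\end{definition}

The set $B$ may depend on the whole execution, so faulty rounds are chosen with hindsight.

\begin{theorem}\label{thm:protocol}
Let $\eta_0=1/2080$. Every layered circuit with $n$ inputs, fan-in $d$ and cost $L$ has a register protocol with $T,r=O(L)$ and $D=d^{O(1)}$, whose validity conditions can be computed in time $2^{O(L)}\poly(n,d)$, such that:
\begin{itemize}
\item (Completeness) If $x$ is a solution, then some strategy always has defect $0$.
\item (Soundness) If $x$ is not a solution, then every strategy has defect greater than $\eta_0$ with probability at least $\mu/2$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:compile}
For every $\eta>0$ there is $\eps>0$ such that the following holds. Every register protocol can be converted into a CSP with a distinguished string $X$ of $cn$ variables and a tree decomposition of width $O(n+D^2T)$, such that:
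\begin{itemize}
\item (Completeness) If some strategy for $x$ always has defect $0$, then some assignment with $X=\enc(x)$ has error $0$.
\item (Soundness) If an assignment has error at most $\eps$, then some strategy for $x=\dec(X)$ has expected defect at most $\eta$.
\end{itemize}
The running time is $2^{O(r+T+D^2+n^{2/3})}$ times the time to compute a validity condition. The implicit constants depend only on $\eta$.
\end{theorem}

We prove these theorems in the next two sections. Together they give the PCP theorem.

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
Apply Theorem~\ref{thm:compile} with $\eta=\mu\eta_0/4$ to the protocol of Theorem~\ref{thm:protocol}. Completeness, width and running time follow directly. If $x$ is not a solution, then every strategy has expected defect at least $\mu\eta_0/2>\eta$. Hence $\dec(X)$ is a solution for every assignment of error at most $\eps$.

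Suppose that the CSP has $m$ constraints. Replace each constraint of probability $p$ by $\lceil pm\rceil$ unweighted copies. There are at most $2m$ copies, so this loses a factor of at most two in $\eps$. Then replace each copy by $O(1)$ clauses on its variables and $O(1)$ fresh ones, and give these clauses a new leaf bag. This loses another constant factor.
\end{proof}

\section{A Fault-Tolerant Register Protocol}\label{sec:protocol}

In this section we prove Theorem~\ref{thm:protocol}. Let $Q=2d$ and $\ell=Q^{10}$. Let $q$ be the least power of two with $q\ge2(2d\ell+4)/\eta_0$, and let $\F$ be the field of size $q$. From now on, forms may have coefficients in $\F$.

\subsection{Claims and Their Weights}

Define $w_1=\ell$ and $w_{h+1}=2\ell R_hw_h$ for $h\in[H]$. A \emph{term of layer $h\in[H]$} is a product of $d$ forms of depth $h-1$, and its \emph{weight} is $w_h$. An \emph{expression} is a formal sum of an affine function of $x$ and a list of terms, each labeled with its layer. Its weight is the total weight of its terms. Scalars can be absorbed into factors, so the weight of a linear combination of expressions is at most the sum of their weights.

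By writing out its gates, we regard a form of depth $h-1$, where $h\le H+1$, as an expression of weight at most
\begin{equation}\label{eq:form}
\sum_{h'<h}R_{h'}w_{h'}=\frac1{2\ell}\sum_{h'<h}w_{h'+1}\le\frac{w_h}{\ell}.
\end{equation}

A \emph{claim} is a pair $(f,v)$ of an expression and a value in $\F$. It is \emph{true} if $f(x)=v$. We form linear combinations of claims coordinatewise. Expressions will depend only on the verifier's coins, and the prover will supply the values.

\begin{lemma}\label{lem:reduce}
Let $(f,v)$ be a claim of weight at most $Q^j$, where $j>8$. There is a one-round reduction of the following kind. The prover sends a \emph{reply} of $2d\ell+1$ field elements, which is \emph{admissible} if it satisfies one equation involving $v$. The verifier then picks $(z,\beta)\in\F^2$ uniformly and obtains a claim $(f',v')$, such that:
\begin{enumerate}
\item The expression $f'$ depends only on $f,j,z,\beta$ and has weight at most $Q^{j-8}$. Given these, $v'$ is linear in the reply.
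\item If $(f,v)$ is true, then some admissible reply makes $(f',v')$ true for all $(z,\beta)$.
\item If $(f,v)$ is false, then for every admissible reply, $(f',v')$ is true with probability at most $2d\ell/q$.
\item The equation can be checked by a Boolean circuit of size $d^{O(1)}$. It is linear in $v$ and the reply, unless $j$ belongs to a fixed set of at most $10H$ \emph{critical} values.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be the affine part of $f$. Call a term \emph{heavy} if its weight exceeds $Q^j/\ell$, and \emph{light} otherwise. There are fewer than $\ell$ heavy terms. There are none unless $Q^{j-10}<w_h\le Q^j$ for some $h\in[H]$, and we call such $j$ critical.

For each layer, divide its light terms into packets of $\ell$ terms, filling the last packet with zero terms. Fix distinct $\alpha_1,\dots,\alpha_\ell\in\F$, and let $\lambda_1,\dots,\lambda_\ell$ be their Lagrange polynomials. Write the $b$th term of a packet as $\prod_{e=1}^dg_{b,e}$, and put
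\[
P(Z)=\sum_{\text{packets}}\ \prod_{e=1}^d\ \sum_{b=1}^{\ell}\lambda_b(Z)\,g_{b,e}.
\]
Then $P$ has degree less than $d\ell$ in $Z$, and $\sum_bP(\alpha_b)$ equals the sum of the light terms. For each $z\in\F$, $P(z)$ is an expression with one term per packet. The full packets contribute weight at most $Q^j/\ell$. The incomplete ones contribute at most $2Q^j/\ell$, because there is at most one per layer and $w_{h+1}\ge2w_h$.

The reply consists of a value $\hat a$ for $a$, a value $\hat g$ for each factor $g$ of each heavy term, and a polynomial $p$ of degree less than $d\ell$. We pad it to the stated length. It is admissible if
\[
v=\hat a+\sum_{\text{heavy terms}}\ \prod_{\text{factors }g}\hat g+\sum_{b=1}^\ell p(\alpha_b).
\]
The verifier lists the claim $(a,\hat a)$, all claims $(g,\hat g)$, and the claim $(P(z),p(z))$. It combines these at most $d\ell+1$ claims with coefficients $1,\beta,\beta^2,\dots$ to obtain $(f',v')$. By \eqref{eq:form}, the factors of the heavy terms have total weight at most $dQ^j/\ell$. So $f'$ has weight at most $(d+3)Q^j/\ell\le Q^{j-8}$.

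This gives Items 1 and 4. For Item 2, the prover sends the true values and the polynomial $P$ evaluated at $x$. For Item 3, an admissible reply to a false claim must contain a wrong value or a wrong polynomial. So some listed claim is false, except with probability $d\ell/q$ over $z$. In that case $f'(x)-v'$ is a nonzero polynomial in $\beta$ of degree at most $d\ell$.
\end{proof}

\subsection{The Protocol: Proof of Theorem~\ref{thm:protocol}}

\begin{proof}[Proof of Theorem~\ref{thm:protocol}]
Let $T$ be the least power of $64$ with $T\ge\max\{64,H^2,\log_Qw_{H+1}\}$. We have $\log w_{H+1}=10(H+1)\log Q+\sum_{h\le H}\log(2R_h)$, and hence $T\log Q=O(L)$.

A \emph{predecessor} of a dyadic interval $I$ of scale $i$ is a dyadic interval of scale $i-1$, $i$ or $i+1$ that ends immediately before $I$ begins. There is at most one of each scale, and the lifetime of each contains $I$.

\begin{description}
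\item[Root Claim:] Before round $0$, the verifier applies $\enc$ to the vector of outputs of the circuit and picks a random coordinate $f_0$. This is a form of depth $H$, so its weight is at most $Q^T$ by \eqref{eq:form}. The \emph{root claim} is $(f_0,0)$, and its \emph{level} is $T$.

\item[Registers:] An interval of scale $i$ has a \emph{slot} $j$ for each multiple $j$ of $2^i$ in $[0,3T]$. The slot holds $i+1$ claims of weight at most $Q^j$. The register stores the values of these claims. For $i=0$, it also stores a reply as in Lemma~\ref{lem:reduce} for every slot $j>8$.

\item[Exported Claims:] An interval of positive scale \emph{exports} the claims of each slot $j$ at level $j$. A singleton $\{t\}$ with $t<T-1$ exports the reduced claim of each slot $j>8$ at level $j-8$. All its reductions use the same pair $(z,\beta)$, which is drawn between rounds $t$ and $t+1$.

\item[Filling the Slots:] Let $I$ have scale $i$. Consider the root claim and the claims exported by the predecessors of $I$. Such a claim of level $j'$ \emph{feeds} the least slot $j\ge j'+i+2$ of $I$, if there is one. Note that
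\begin{equation}\label{eq:feed}
j\le j'+i+1+2^i\le j'+2|I|.
\end{equation}
The levels feeding one slot lie among $2^i$ consecutive integers. So at most $2i+(i+1)+(i+2)+1=4i+4$ claims feed it. We add claims $(0,0)$ to reach this number. Just before the first round of $I$, the verifier draws a uniform matrix $\Lambda_I\in\F^{(i+1)\times(4i+4)}$. The claims in each slot are obtained by applying $\Lambda_I$ to the claims that feed it. Their weight is at most $(4i+4)Q^{j-i-2}\le Q^j$, as required.

\item[Validity:] The message $M_t$ is valid if its views satisfy three conditions.
\begin{enumerate}
\item[(V1)] For every dyadic $I\ni t$, the values in the view of $I$ are those obtained by the above rule from the views of the predecessors of $I$.
\item[(V2)] The replies in the view of $\{t\}$ are admissible.
\item[(V3)] The claims in slots $0,\dots,8$ of the view of $\{t\}$ are true.
\end{enumerate}
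\end{description}

Condition (V1) is affine over $\F_2$, and so is (V2) outside the critical slots. The expressions in (V3) are affine in $x$, since $w_1>Q^8$. As $H\le\sqrt T$, a circuit of size $d^{O(1)}\sqrt T$ checks (V3) and the critical slots. The registers also have the required lengths for some $D=d^{O(1)}$. The logarithm of the number of outcomes is
\[
O\Big(\log(2R_{H+1})+\sum_{i}\frac{T}{2^i}(i+1)^2\log q\Big)=O(L).
\]
Every expression has at most $Q^{3T}=2^{O(L)}$ terms, which gives the bound on the running time.

\paragraph{Completeness Analysis.}
If $x$ is a solution, then the root claim is true. The prover fills every register with the true values and with the replies from Item 2 of Lemma~\ref{lem:reduce}. These are determined at the start of the lifetime, and the prover repeats them throughout it. All exported claims are true, so every message is valid.

\paragraph{Soundness Analysis.}
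Fix a strategy and an $x$ that is not a solution. The root claim is false with probability at least $\mu$. We condition on any choice of $f_0$ for which it is false.

For a dyadic interval $I$ and a round $t\in I$, let $\lev(I,t)$ be the least slot in which the view of $I$ in $M_t$ has a false claim, or $\infty$ if there is none. We call $I$ \emph{unlucky} in either of the following cases.
\begin{itemize}
\item $I=\{t\}$ with $t<T-1$, the message $M_t$ is valid, $j=\lev(I,t)$ is finite, and the reduced claim of slot $j$ is true. Here $j>8$ by (V3).
\item One can choose a round in each predecessor of $I$ so that the following happens. Compute the claims exported by each predecessor from its view in the chosen round. Then some slot of $I$ is fed by a false claim, but $\Lambda_I$ produces only true claims in the least such slot.
\end{itemize}
The first case has probability at most $2d\ell/q$. In the second, let $I$ have scale $i$. There are at most $2\cdot8^i$ choices of rounds. For each choice, the slot and its nonzero vector of errors are independent of $\Lambda_I$, which maps this vector to zero with probability $q^{-i-1}$. The union $U$ of the unlucky intervals therefore satisfies
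\[
\frac{\E|U|}{T}\le\frac{2d\ell}q+\sum_{i\ge0}\frac{2\cdot8^i}{q^{i+1}}\le\frac{2d\ell+4}{q}\le\frac{\eta_0}2.
\]
So $|U|\le\eta_0T$ with probability at least $1/2$. Fix such an execution, and suppose that it is explained by a set $B$ with $|B|\le\eta_0T$. It suffices to derive a contradiction.

Let $B'=B\cup U$. Call a round \emph{calm} if $B'$ has density at most $1/260$ in every subinterval of $[0,T)$ that contains it. The other rounds are covered by intervals of larger density, and a minimal such cover contains each round at most twice. So at most $2\cdot260\,|B'|\le T/2$ rounds are not calm.

Call a dyadic interval $I$ \emph{safe} if $I\subseteq(t-4|I|,t+4|I|)$ for some calm round $t$. We use two facts about safe intervals.

\begin{claim}\label{cl:step}
Every safe interval $I$ contains a round $t_I\notin B'$. Fix such rounds and write $\lev(I)=\lev(I,t_I)$. Then $\lev(I)\le T+2|I|$. Moreover, if $J$ is a safe predecessor of $I$ and $\lev(J)+2|I|\le3T$, then
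\[
\lev(I)\le\lev(J)+2|I|-8\cdot\mathbf 1[\,|J|=1\,].
\]
\end{claim}

\begin{claim}\label{cl:whitney}
If $t<t'$ are calm, then $[t,t']$ can be partitioned into safe intervals such that the first is $\{t\}$, the last is $\{t'\}$, and each is a predecessor of the next.
\end{claim}

We first finish the analysis using these claims. Apply Claim~\ref{cl:whitney} to all pairs of consecutive calm rounds. This gives disjoint safe intervals $I_1,\dots,I_p$, each a predecessor of the next, that include all calm rounds as singletons. Their total length is at most $T$. By induction on $k$, Claim~\ref{cl:step} applies at each step and gives
\[
\lev(I_k)\le T+2\sum_{k'\le k}|I_{k'}|-8\cdot\big|\{k'<k:|I_{k'}|=1\}\big|\le3T.
\]
In particular, $\lev(I_p)\le3T-8(T/2-1)<0$. This is impossible, since slots are nonnegative.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:step}]
Let $I=[u,u+a)$, and let $t$ be a calm round that makes it safe. The interval $I$ and the lifetimes of its predecessors lie in $[u-2a,u+4a)\subseteq(t-6a,t+7a)$. This range contains at most $13a/260=a/20$ rounds of $B'$. Since predecessors have length at least $a/2$, both $I$ and each predecessor contain a round outside $B'$. In particular, none of them is unlucky. The lifetime of each predecessor contains $I$, so $B$ has density at most $1/20$ in it.

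Choose a round outside $B'$ in each predecessor, taking $t_J$ in $J$. By Definition~\ref{def:explain}(ii), the view of each predecessor in its chosen round equals its view in round $t_I$. Now $M_{t_I}$ satisfies (V1), and $I$ is not unlucky. Hence $\lev(I)$ is at most the least slot fed by a false claim.

The root claim is false and has level $T$, so \eqref{eq:feed} gives the first bound. If $|J|>1$, then $J$ exports a false claim at level $\lev(J)$. If $|J|=1$, then $M_{t_J}$ is valid and $J$ is not unlucky, so $J$ exports a false claim at level $\lev(J)-8$. The hypothesis $\lev(J)+2|I|\le 3T$ ensures that this claim feeds a slot, and \eqref{eq:feed} gives the second bound.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:whitney}]
We use a Whitney decomposition. Call a dyadic interval $I\subseteq[t,t']$ \emph{interior} if $[t,t']$ contains at least $|I|-1$ rounds on each side of it. All singletons in $[t,t']$ are interior, so the maximal interior intervals partition $[t,t']$. The first is $\{t\}$ and the last is $\{t'\}$.

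If an interior interval has length $a\ge2$, then the dyadic intervals of length $a/2$ next to it on either side are interior. Thus the lengths of adjacent parts differ by a factor of at most two, and each part is a predecessor of the next.

Finally, let $I$ be a part of length $a$. Its dyadic parent is not interior, so $[t,t']$ has fewer than $2a-1$ rounds on one side of the parent. Hence $I\subseteq[t,t+4a)$ or $I\subseteq(t'-4a,t']$, and $I$ is safe.
\end{proof}

\section{From Register Protocols to CSPs of Small Treewidth}\label{sec:compile}

In this section we prove Theorem~\ref{thm:compile}. Applying Theorem~\ref{thm:pcpp} to an entire message would lose a polylogarithmic factor in width. We avoid this with the following lemma, which is proved in Section~\ref{sec:linear}.

\begin{lemma}\label{lem:linear}
For every $\xi>0$ there is $\eps>0$ such that the following holds. Given an affine system with solution set $\mathcal U\subseteq\F_2^k$ and a linear map $P:\F_2^k\to\F_2^u$, one can construct, in time $2^{O(k^{2/3})}$ times a polynomial in the input length, a test with inputs $y\in\F_2^k$ and $z\in\F_2^{cu}$ and inner width $O(k)+\tO(u)$, such that:
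\begin{itemize}
\item (Completeness) If $y\in\mathcal U$ and $z=\enc(Py)$, then the input extends to an assignment of error $0$.
\item (Soundness) If an assignment has error at most $\eps$, then $y$ is within distance $\xi$ of some $y^*\in\mathcal U$ with $Py^*=\dec(z)$.
\end{itemize}
\end{lemma}

\subsection{The Construction: Proof of Theorem~\ref{thm:compile}}

\begin{proof}[Proof of Theorem~\ref{thm:compile}]
Let $\xi<\mu/4$ be a small positive constant depending on $\eta$. Put $A=T^{2/3}$, $\nu=5\tau/6$ and $N=2^\nu=T^{5/6}$. An \emph{epoch} is a dyadic interval of length $A$, and we number the epochs from $0$. A register is \emph{short} if its scale is at most $2\tau/3$, and \emph{long} otherwise. The lifetime of a long register is a union of epochs. The views of long registers in one message have $O(D\tau T^{1/3})$ bits in total.

\begin{description}
\item[Groups:] Consider a short register of scale $i$, and let $b=2^{\lfloor i/2\rfloor}$. Using Lemma~\ref{lem:rs}, encode each view into \emph{pieces} numbered $0,\dots,b-1$, so that distinct views agree in at most $b/2$ pieces. Since $2^{3i/2}\le T$, a piece has $O(D(i+1)T2^{-3i/2})$ bits. We define two kinds of \emph{groups} of rounds, and give each member of a group a \emph{string}.
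\begin{itemize}
\item Each dyadic interval of length $b$ in the lifetime is a \emph{row group}. The string of a member is its view of the register.
\item For each residue $\rho$ modulo $b$, the rounds of the lifetime with this residue form a \emph{column group}. The string of a member is piece $\rho$ of its view.
\end{itemize}
Each round belongs to at most six groups of each scale.

\item[Addresses:] For $0\le h<\nu$, let $e(h)=\lfloor4h/5\rfloor$. We toss an extra \emph{address coin} for $h$ just before every round whose number is an odd multiple of $2^{e(h)}$. For this purpose we add rounds $T,\dots,T+A$, in which no message is sent. At most two address coins are tossed before each round. The address $\addr(t)\in\{0,1\}^\nu$ has as its $h$th bit the first coin for $h$ tossed after round $t$. This coin is known by round $t+2^{e(h)+1}\le t+A$.

Call $h$ \emph{shared} by a group $S$ if no coin for $h$ is tossed between the first and the last round of $S$. The addresses of all members of $S$ agree in the shared bits, and these bits are tossed after the last round of $S$. Let $N_S$ be the number of possible values of the shared bits.

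Suppose that $S$ lies in an interval of length $2^p$. This interval contains only one multiple of $2^p$. So at most two indices with $e(h)\ge p$ are not shared, while at most $5p/4+1$ indices have $e(h)<p$. Hence
\begin{equation}\label{eq:shared}
N_S\ge N\cdot2^{-5p/4-3}.
\end{equation}

\item[Fingerprints:] For a group $S$ of scale $i$, use Lemma~\ref{lem:rs} with $\delta=\xi2^{-i/8}$ to encode its strings into $N_S$ symbols, indexed by the values of the shared bits. We call these symbols \emph{fingerprints}. In \eqref{eq:shared}, we may take $p=\lfloor i/2\rfloor$ for rows and $p=i+2$ for columns. Since
\[
-i+\tfrac{5i}8+\tfrac i8\le-\tfrac i8\qquad\text{and}\qquad-\tfrac{3i}2+\tfrac{5i}4+\tfrac i8=-\tfrac i8,
\]
a fingerprint has $O(D(i+1)2^{-i/8}T^{1/6}+\tau)$ bits in both cases.

For $\alpha\in\{0,1\}^\nu$, let $\sigma_t(\alpha)$ list, for every group $S\ni t$, the fingerprint of the string of $t$ indexed by the bits of $\alpha$ that $S$ shares. Summing over the scales, this list has $O(DT^{1/6}+\tau^2)=O(DT^{1/6})$ bits. Pad all lists with zeros to a common length $m=O(DT^{1/6})$ with $Nm\ge12DT$.

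\item[Encoding of a Message:] The encoding $\enc_t(M_t)$ has two halves of length $cNm=O(DT)$. The first is a \emph{table} with one entry $\enc(\sigma_t(\alpha))$ for every $\alpha\in\{0,1\}^\nu$. The second is $\enc(M_t)$, with $M_t$ padded to $Nm$ bits. The map $\enc_t$ is linear, does not depend on the coins, and has distance at least $\mu/2$.

\item[Variables:] A \emph{history at round $t$} is an outcome of all coins tossed before round $t$, including address coins. The histories form a tree, with an additional root that precedes all coins. The root has the string $X$. Each history at a round $t<T$ has a fresh string $O_t$, intended to be $\enc_t(M_t)$. If $t$ begins epoch $k$, the history also has a fresh string $Y_k$. It is intended to be the encoding under $\enc$ of the views of long registers in $M_t$, padded to a length independent of $k$.

\item[Constraints:] Draw all coins, and use the copies of the strings along the resulting path. With probability $1/3$ each, draw a constraint from one of the following tests. Each test has fresh auxiliary variables for every history at the round where it is placed.
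\begin{itemize}
\item \emph{The local test of a random round $t<T$}, placed at round $t$. Let $t$ lie in epoch $k$. The test has auxiliary strings $z,z'$ and three parts of equal weight.

The first applies Lemma~\ref{lem:linear} to $(O_t,z)$. Here $\mathcal U$ consists of the encodings of the messages that satisfy the affine validity equations. The map $P$ extracts the bits read by the validity circuit and the views of long registers.

The second applies Lemma~\ref{lem:linear} to $(X,z')$. Here $\mathcal U$ is the image of $\enc$, and $P$ computes the linear functions of $x$ read by the validity circuit.

The third is a PCPP for the statement that $z,z',Y_k$ are codewords, that the validity circuit accepts the values in $z,z'$, and that the views of long registers in $z$ and $Y_k$ agree.

\item \emph{The window test of a random epoch $k$}, placed at round $\min\{(k+4)A,T+A\}$. The \emph{window} is $[kA,(k+3)A)\cap[0,T)$. It contains the lifetime of every short register whose interval lies in epoch $k$. The test is a PCPP on the concatenation of the table entries $O_t[\addr(t)]$ over all $t$ in the window. It checks that the entries are codewords and that, for each group of each such register, all members list the same fingerprint.

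\item \emph{The global test}, placed at round $T$. This is a PCPP on the concatenation of all $Y_k$. It checks that they are codewords and that each long register has the same view in all epochs of its lifetime.
\end{itemize}
\end{description}

\paragraph{Treewidth Analysis.}
We use the tree of histories. Every bag contains $X$. The bag of a history at round $t$ also contains all $Y_k$ sent so far and, if $t<T$, all of $O_t$. Finally, for each $t'<T$ with $t-4A\le t'<t$, it contains those table entries of $O_{t'}$ that are consistent with the bits of $\addr(t')$ known at round $t$. A variable that leaves the bags along a path never returns, so it occupies a subtree.

If $t-t'=g$, then bit $h$ of $\addr(t')$ is known whenever $4h/5+1\le\log g$. So at most $1+N(g/2)^{-5/4}$ entries of $O_{t'}$ remain. Summing over $1\le g\le4A$ gives $O(A+N)=O(N)$ entries, which have $O(DT)$ bits. The strings $Y_k$ have $O(D\tau T^{2/3})$ bits in total. Hence each bag has size $O(n+DT)$.

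The inputs of every test lie in the bag where it is placed. For a window test, this is because all addresses in the window are known by then, and all its rounds have age at most $4A$. A local test has inner width $O(n+DT)+\tO(D\sqrt T)$. A window test has $\tO(Am)=\tO(DT^{5/6})$ variables, and the global test has $\tO(DT^{2/3})$. Attach the decomposition of each test at its history, adding the bag of this history to all its bags. The resulting width is $O(n+D^2T)$.

There are $2^{r+O(T)}$ histories. Given the validity condition, each test is constructed in time $2^{O(n^{2/3}+(DT)^{2/3})}$. Since $(DT)^{2/3}\le D^2+T$, the running time is as stated.

\paragraph{Completeness Analysis.}
Give all strings their intended values under a strategy that always has defect $0$. All messages are valid, and all views of each register are equal. The members of a group then have equal strings. Their addresses agree in the shared bits, so they list equal fingerprints. Thus the inputs of every test extend to an assignment of error $0$.

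\paragraph{Soundness Analysis.}
Fix an assignment of error at most $\eps$, and let $x=\dec(X)$. At each history, let $M_t$ be a message whose encoding under $\enc_t$ is nearest to $O_t$. Views, strings and the lists $\sigma_t$ now refer to these messages.

\begin{claim}\label{cl:bad}
If $\xi$ and then $\eps$ are chosen small enough, then for each outcome of the coins there is a set $B_0$ of rounds such that $\E|B_0|\le\eta T/10$ and:
\begin{enumerate}
\item $M_t$ is valid for all $t\notin B_0$.
\item For each long register, all rounds of its lifetime outside $B_0$ have the same view.
\item If at least half of the members of a group lie outside $B_0$, then these members have the same string.
\end{enumerate}
\end{claim}

Assume the claim for now. Let $B$ be the union of all dyadic intervals in which $B_0$ has density greater than $1/10$. Then $B_0\subseteq B$. The maximal such intervals are disjoint, so $|B|\le10|B_0|$. We show that $B$ explains the execution. Only condition (ii) for short registers needs an argument.

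Consider a short register such that $B$ has density at most $1/20$ in its lifetime, and let $t,t'\notin B$ lie in this lifetime. The set $B_0$ has density at most $1/10$ in the row group of $t$. By Item 3, all members of this row outside $B_0$ have the same view as $t$. The same holds for $t'$. The column groups have equal sizes, so at most a $1/10$ fraction of them have more than half of their members in $B_0$.

Thus, for at least a $7/10$ fraction of the residues $\rho$, Item 3 applies to column $\rho$, and this column meets both rows outside $B_0$. For each such $\rho$, the views of $t$ and $t'$ have the same piece $\rho$. Since $7/10>1/2$, the views are equal.

The expected defect is therefore at most $\eta$. Fix the address coins so that this remains true. Each $M_t$ is then a function of the protocol's coins before round $t$, so we have obtained a strategy.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:bad}]
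All implicit constants in this proof are absolute. Choose $\eps_1\le\xi$ such that $3c_0\eps_1<\mu/2$ and $3\eps_1$ is at most the threshold of Lemma~\ref{lem:linear} for $\xi$. Say that a test \emph{passes} if its error is at most $\eps_1$. By Markov's inequality, a random test of each of the three kinds fails with probability at most $3\eps/\eps_1$.

Suppose that the local test of round $t$ passes. Since $\xi<\mu/4$, the codewords given by Lemma~\ref{lem:linear} must be $\enc_t(M_t)$ and $\enc(x)$. The decodings of $z,z',Y_k$ satisfy the statement of the PCPP. Hence $O_t$ is within distance $\xi$ of $\enc_t(M_t)$, the message $M_t$ is valid, and its views of long registers are those in $\dec(Y_k)$.

For each window test or global test that passes, fix an accepted input within distance $c_0\eps_1$ of the assigned one, and call it the \emph{reference}. Put a round $t$ of epoch $k$ into $B_0$ in any of the following cases.
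\begin{enumerate}
\item[(a)] Its local test, the test of a window containing it, or the global test fails.
\item[(b)] Its local test passes, but $\dec(O_t[\addr(t)])\ne\sigma_t(\addr(t))$.
\item[(c)] For a passing window test or global test, $O_t[\addr(t)]$ or $Y_k$ decodes differently from its counterpart in the reference.
\item[(d)] For some group $S\ni t$, at least $|S|/4$ members have a string different from that of $t$, but the same fingerprint at the value taken by the shared bits.
\end{enumerate}

We bound the probability of each case for a uniformly random round. Each round lies in at most three windows, so (a) has probability $O(\eps/\eps_1)$.

In (b), at most a $4\xi/\mu$ fraction of the table entries decode incorrectly. The address of $t$ is uniform and independent of the history at round $t$. So (b) has probability $O(\xi)$.

In (c), the input of the test consists of blocks of equal length, and at most a $2c_0\eps_1/\mu$ fraction of them decode differently from the reference. So (c) has probability $O(\xi)$.

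In (d), all strings of $S$ are determined before its shared bits are tossed. If $S$ has scale $i$, two different strings therefore get the same fingerprint with probability at most $\xi2^{-i/8}$. By Markov's inequality and a union bound over the groups containing $t$, (d) has probability at most $\sum_i6\cdot4\xi2^{-i/8}=O(\xi)$.

Altogether $\E|B_0|=O(\xi+\eps/\eps_1)T$, which is at most $\eta T/10$ for suitable $\xi$ and $\eps$.

Item 1 follows from (a), and Item 2 from (a) and (c). For Item 3, cases (a)--(c) show that all members of a group $S$ outside $B_0$ have the same fingerprint. Let $t,t'$ be two of them. By (d), fewer than $|S|/4$ of these members have a string different from that of $t$, and likewise for $t'$. There are at least $|S|/2$ such members, so one of them agrees with both.
\end{proof}

\subsection{Testing Linear Systems with Linear Width}\label{sec:linear}

We now prove Lemma~\ref{lem:linear}. The first half of the test checks an interleaved code through a random linear combination, as in \cite{RVW13,AHIV17}. We give the whole argument because we need to control both the width and the size.

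\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Let $a=\lceil k^{1/3}\rceil$ and $b=\lceil k^{2/3}\rceil$, so that $k\le ab\le4k$. Pad $y$ with zeros to an $a\times b$ matrix $Y$, and add equations saying that the padding is zero. Let $G\in\F_2^{ca\times a}$ be the generator matrix of $\enc$. Introduce a $ca\times cb$ array $\mathcal Z$ whose upper left $a\times b$ corner is $Y$ and whose other entries are auxiliary. Its $i$th row is intended to be the encoding of the $i$th row of $GY$.

Consider the affine system ``$Y\in\mathcal U$ and $PY=\zeta$'' in the unknowns $(Y,\zeta)$. Apply $\enc$ to its vector of residuals. This gives an equivalent system in which every non-solution violates at least a $\mu$ fraction of the equations. Write equation $e$ of the new system as
\[
\tr(YA_e^{\top})=\phi_e(\zeta),
\]
where $A_e\in\F_2^{a\times b}$ and $\phi_e$ is affine. The test has two parts of equal weight.

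\begin{description}
\item[Proximity Check:] For each $v\in\F_2^b$, there is an auxiliary string $W_v$, intended to be $\enc(Yv)$. Pick $v$ and $i\in[ca]$ uniformly. Run a PCPP for the statement that row $i$ of $\mathcal Z$ and $W_v$ are codewords $\enc(\chi)$ and $\enc(\omega)$ with $\langle\chi,v\rangle=(G\omega)_i$.
\item[Equation Check:] For each $e$, there is an auxiliary string $W'_e$, intended to encode the $a\times a$ matrix $YA_e^\top$. Pick $e$, $i\in[ca]$ and $v\in\F_2^a$ uniformly. Run a PCPP for the statement that row $i$ of $\mathcal Z$, $W'_e$ and $z$ are codewords $\enc(\chi)$, $\enc(\Pi)$ and $\enc(\zeta)$ with
\[
\tr\Pi=\phi_e(\zeta)\qquad\text{and}\qquad\langle\chi,A_e^\top v\rangle=(G\Pi v)_i.
\]
\end{description}

Each statement has a circuit of size $O(k^{2/3}+u)$. For the decomposition, put the auxiliary entries of $\mathcal Z$ in every bag. Give the root one child for each string $W_v$ or $W'_e$. Below this child, put one bag for each PCPP that reads the string, containing the string and the variables of the PCPP. The inner width is $O(k)+\tO(k^{2/3}+u)=O(k)+\tO(u)$. The running time is as stated.

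\paragraph{Completeness.} The intended values satisfy every statement.

\paragraph{Soundness.} Suppose that the error is at most $\eps$. If a PCPP has error below $\mu/(2c_0)$, then the decodings of its inputs satisfy its equations. By Markov's inequality, this holds for all but an $O(\eps)$ fraction of the PCPPs in each part.

Let $Z\in\F_2^{ca\times b}$ consist of the decoded rows of $\mathcal Z$. By the proximity check, the expected distance of $Zv$ from the image of $G$ is $O(\eps)$. Distance from a linear code is subadditive, and every vector is a sum of two uniformly distributed vectors. So for \emph{every} $v$, this distance is at most some $\theta=O(\eps)$. We may assume that $\theta<\mu/3$.

Let $\Delta(v)$ be the difference between $Zv$ and its nearest codeword. The vector $\Delta(v)+\Delta(v')+\Delta(v+v')$ is a codeword of relative weight at most $3\theta<\mu$, so it is zero. Thus $\Delta$ is linear, and $Z=GY^*+\Delta$ for some matrix $Y^*$. Each nonzero row of $\Delta$ gives a nonzero coordinate of $\Delta v$ for half of all $v$. Hence at most a $2\theta$ fraction of the rows of $\Delta$ are nonzero.

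By Theorem~\ref{thm:pcpp}, the rows of $\mathcal Z$ are on average within distance $O(\eps)$ of the encodings of the rows of $Z$. So $\mathcal Z$ is within distance $O(\eps)$ of the intended array for $Y^*$. The input $y$ occupies a constant fraction of the array. It is therefore within distance $O(\eps)$ of the corresponding part $y^*$ of $Y^*$, and this is at most $\xi$ for small $\eps$.

It remains to show that $(Y^*,\dec(z))$ solves the system. If it does not, then it violates at least a $\mu$ fraction of the equations. Fix a violated equation $e$, and let $\Pi=\dec(W'_e)$. If $\Pi=Y^*A_e^\top$, then the trace condition fails for all $i$ and $v$. Otherwise, $\Pi v\ne Y^*A_e^\top v$ for at least half of all $v$. For each such $v$, the vectors $G\Pi v$ and $ZA_e^\top v$ differ in at least a $\mu-2\theta\ge\mu/3$ fraction of the coordinates. So the decoded inputs violate the equations of at least a $\mu^2/6$ fraction of the PCPPs in the equation check. For small $\eps$, this is a contradiction.
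\end{proof}

\section{Conclusion and Open Questions}

We have shown that, unless $\FPT=\W[2]$, approximating Max-3SAT, Max-Cut, Weighted Independent Set and Weighted Vertex Cover within some constant factor cannot be done in time subexponential in the treewidth. This recovers a consequence of Gap-ETH from an assumption that mentions neither a gap nor a specific running time.

Our constant $\eps$ is small, and parallel repetition does not preserve treewidth. Does a $(7/8+\eps)$-approximation of Max-3SAT also require time exponential in the treewidth? It is natural to ask as well whether Theorem~\ref{thm:main} holds for pathwidth. Our decomposition has depth about $\log N$, and the usual conversion to a path decomposition loses this factor.

One may also try to weaken the assumption, ideally to the hardness of the exact problem on the same treewidth. That would amount to a PCP theorem that preserves treewidth on every instance. Finally, our formulas have polynomially many variables, so Theorem~\ref{thm:main} does not settle whether the Parameterized Inapproximability Hypothesis \cite{LRSZ20} follows from $\FPT\ne\W[1]$.

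\begin{thebibliography}{BCGRS17}
\small

\bibitem[ACY22]{ACY22} G. Arnon, A. Chiesa, and E. Yogev. Hardness of approximation for stochastic problems via interactive oracle proofs. In \emph{CCC}, 2022.

\bibitem[AHIV17]{AHIV17} S. Ames, C. Hazay, Y. Ishai, and M. Venkitasubramaniam. Ligero: Lightweight sublinear arguments without a trusted setup. In \emph{CCS}, 2017.

\bibitem[Ant26]{Ant26} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026.

\bibitem[BCGRS17]{BCGRS17} E. Ben-Sasson, A. Chiesa, A. Gabizon, M. Riabzev, and N. Spooner. Interactive oracle proofs with constant rate and query complexity. In \emph{ICALP}, 2017.

\bibitem[BCS16]{BCS16} E. Ben-Sasson, A. Chiesa, and N. Spooner. Interactive oracle proofs. In \emph{TCC}, 2016.

\bibitem[BGHSV06]{BGHSV06} E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, and S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J. Comput.}, 36(4), 2006.

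\bibitem[BGNS21]{BGNS21} H. L. Bodlaender, C. Groenland, J. Nederlof, and C. M. F. Swennenhuis. Parameterized problems complete for nondeterministic FPT time and logarithmic space. In \emph{FOCS}, 2021.

\bibitem[BS08]{BS08} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem[CFLS97]{CFLS97} A. Condon, J. Feigenbaum, C. Lund, and P. Shor. Random debaters and the hardness of approximating stochastic functions. \emph{SIAM J. Comput.}, 26(2), 1997.

\bibitem[DF95]{DF95} R. G. Downey and M. R. Fellows. Fixed-parameter tractability and completeness I: Basic results. \emph{SIAM J. Comput.}, 24(4), 1995.

\bibitem[Din07]{Din07} I. Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 54(3), 2007.

\bibitem[Din16]{Din16} I. Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128, 2016.

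\bibitem[DR06]{DR06} I. Dinur and O. Reingold. Assignment testers: Towards a combinatorial proof of the PCP theorem. \emph{SIAM J. Comput.}, 36(4), 2006.

\bibitem[EGS75]{EGS75} P. Erd\H{o}s, R. L. Graham, and E. Szemer\'edi. On sparse graphs with dense long paths. \emph{Comput. Math. Appl.}, 1, 1975.

\bibitem[GKMRW]{GKMRW} V. Guruswami, Karthik C. S., P. Manurangsi, X. Ren, and K. Wu. On inapproximability of reconfiguration problems: PSPACE-hardness and some tight NP-hardness results. arXiv:2312.17140.

\bibitem[GKR15]{GKR15} S. Goldwasser, Y. T. Kalai, and G. N. Rothblum. Delegating computation: Interactive proofs for muggles. \emph{J. ACM}, 62(4), 2015.

\bibitem[GLRSW24]{GLRSW24} V. Guruswami, B. Lin, X. Ren, Y. Sun, and K. Wu. Parameterized Inapproximability Hypothesis under ETH. In \emph{STOC}, 2024. arXiv:2311.16587.

\bibitem[IP01]{IP01} R. Impagliazzo and R. Paturi. On the complexity of $k$-SAT. \emph{J. Comput. Syst. Sci.}, 62(2), 2001.

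\bibitem[LFKN92]{LFKN92} C. Lund, L. Fortnow, H. Karloff, and N. Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM}, 39(4), 1992.

\bibitem[LMS18]{LMS18} D. Lokshtanov, D. Marx, and S. Saurabh. Known algorithms on graphs of bounded treewidth are probably optimal. \emph{ACM Trans. Algorithms}, 14(2), 2018.

\bibitem[LRSZ20]{LRSZ20} D. Lokshtanov, M. S. Ramanujan, S. Saurabh, and M. Zehavi. Parameterized complexity and approximability of directed odd cycle transversal. In \emph{SODA}, 2020.

\bibitem[LV26]{LV26} M. Lampis and M. Vasilakis. The Primal Pathwidth ETH. arXiv:2612.30809, 2026.

\bibitem[MIT26]{MIT26} MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, and J. Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem[Mol26]{Mol26} H. Molter. Running-time lower bounds under FPT $\ne$ W[1]. arXiv:2611.26080, 2026.

\bibitem[MR17]{MR17} P. Manurangsi and P. Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. In \emph{ICALP}, 2017.

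\bibitem[OAI26]{OAI26} OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.

\bibitem[RR20]{RR20} N. Ron-Zewi and R. D. Rothblum. Local proofs approaching the witness length. In \emph{FOCS}, 2020.

\bibitem[RRR16]{RRR16} O. Reingold, G. N. Rothblum, and R. D. Rothblum. Constant-round interactive proofs for delegating computation. In \emph{STOC}, 2016.

\bibitem[RVW13]{RVW13} G. N. Rothblum, S. Vadhan, and A. Wigderson. Interactive proofs of proximity: Delegating computation in sublinear time. In \emph{STOC}, 2013.

\bibitem[Spi96]{Spi96} D. A. Spielman. Linear-time encodable and decodable error-correcting codes. \emph{IEEE Trans. Inf. Theory}, 42(6), 1996.

\end{thebibliography}

\end{document}
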